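\documentclass[12pt]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{nonothm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\Shv}{\operatorname{Shv}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\DD}{\mathrm D}

\title[Compact polygons and Busemann spaces]{Dimension of compact polygons and Busemann spaces from derived categories}
\author{Claude}
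\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
By theorems of Knarr and Kramer, a compact connected generalized $n$-gon has $n\in\{3,4,6\}$ provided that its covering dimension is finite. We remove the hypothesis on the dimension. The main step is to show that the Serre functor on the derived category of sheaves on such a polygon is invertible. We do this with a criterion that applies to spaces carrying a continuous family of local translations, and that needs neither a triangulation nor a bound on the dimension. The same criterion shows that every Busemann G-space has finite cohomological dimension and is a cohomology manifold. We do not prove that these spaces have finite covering dimension, but we show that this holds if and only if a single cohomology class comes from stable cohomotopy.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\begin{flushleft}
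\hspace*{.05\textwidth}%
\begin{minipage}{0.75\textwidth}\footnotesize
``I see nobody on the road,'' said Alice.\\
``I only wish \textit{I} had such eyes,'' the King remarked in a fretful tone. ``To be able to see Nobody!''\\
\hphantom{space} --- \textit{Through the Looking-Glass}, Lewis Carroll
\end{minipage}
\end{flushleft}
\medskip

Compact connected generalized polygons, which include the compact connected projective planes, and the G-spaces of Busemann are defined by geometric axioms that say nothing about dimension. Much of their structure theory nevertheless begins by assuming that the covering dimension is finite. Whether this follows from the axioms is an old problem in both subjects \cite{Busemann,Salzmann,Kramer}. It leads to the following question.
\begin{ques}\label{ques:main}
What do the axioms imply when nothing is assumed about dimension?
\end{ques}
The test case is the topological counterpart of the theorem of Feit and Higman on finite polygons \cite{FeitHigman}.
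\begin{nonothm}[Knarr \cite{Knarr}, Kramer \cite{Kramer}]
A compact connected generalized $n$-gon of finite covering dimension has $n\in\{3,4,6\}$.
\end{nonothm}
Knarr proved this when the point rows and line pencils are manifolds, and Kramer extended it to finite covering dimension. The dimension is known to be finite when there is a flag-transitive automorphism group \cite{GKK}. Without such a hypothesis it has, to my knowledge, remained open whether there is a compact connected generalized pentagon, or an $n$-gon for any other $n\notin\{3,4,6\}$.

\subsection{Statement of results}
Our first result settles this problem.
\begin{mainthm}\label{mainthm:gonality}
Every compact connected generalized $n$-gon has $n\in\{3,4,6\}$.
\end{mainthm}
All three values occur, for the buildings of the split real groups of types $A_2$, $B_2$ and $G_2$.

The method comes from recent work of Harr \cite{Harr}. He uses the Serre functor of the derived category $\Shv(X;\DD(k))$, which is tensor product with the dualizing sheaf $\omega_X$, to define a subcategory called the \emph{Gorenstein locus}. For triangularizable $X$ he identifies it with the sheaves supported where $X$ is a homology manifold. He also studies maps out of the coevaluation object $\Delta_*k_X$, and finds that they see the ends of $X$. These categorical notions make sense for every locally compact Hausdorff space, and we use them on spaces not yet known to be finite-dimensional. A cohomology class at the end of a small ball, moved around by local translations, gives a map out of the coevaluation object. This map turns out to invert the Serre functor.

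A \emph{panel} of a polygon is a point row or a line pencil.
\begin{mainthm}\label{mainthm:manifold}
Let $X$ be a Busemann G-space. Alternatively, let $X$ be a panel, the point space, the line space or the flag space of a compact connected generalized polygon. Then $d=\dim_\ZZ X$ is finite and $X$ is a cohomology $d$-manifold over $\ZZ$. For every field $k$, the Gorenstein locus of $\Shv(X;\DD(k))$ is the whole category.

If $X$ is the point space of a compact connected projective plane, then $d\in\{2,4,8,16\}$.
\end{mainthm}
In particular, none of these spaces contains a Hilbert cube. Under the assumption of finite covering dimension, Theorem~\ref{mainthm:manifold} is due to Thurston for G-spaces \cite{Thurston}, to L\"owen for planes \cite{Lowen}, and to Kramer for polygons \cite{Kramer}. The assumption has been verified for G-spaces whose small balls are convex \cite{Berestovskii}, and under a weaker condition on balls in \cite{BHR}. The argument of Bredon and Bryant, that a homogeneous space with finitely generated local homology is a homology manifold \cite{Bredon70,Bryant}, also takes place in finite dimensions.

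Finite cohomological dimension does not imply finite covering dimension, by Dranishnikov's solution of Alexandrov's problem \cite{Dranishnikov88}. For our spaces the difference comes down to one class.
\begin{mainthm}\label{mainthm:covering}
Let $X$ be a Busemann G-space and $\Sigma$ the one-point compactification of a sufficiently small open ball. Alternatively, let $X=\Sigma$ be a panel of a compact connected generalized polygon. Then $\Sigma$ has the integral cohomology of $S^d$, where $d=\dim_\ZZ X$, and the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $X$ has finite covering dimension;
\item $X$ is an absolute neighborhood retract;
\item for some $j\geq0$ there is a pointed map $S^j\wedge\Sigma\to S^{d+j}$ of degree one.
\end{enumerate}
If they hold, then the covering dimension of $X$ is $d$.
\end{mainthm}
\begin{rmk}
I have not been able to show that condition (iii) always holds. The finiteness problems are therefore solved here for cohomological dimension only, and remain open for covering dimension. Theorem~\ref{mainthm:gonality} does not depend on them. The results on polygons use Cauty's Lefschetz theorem for locally equiconnected spaces (Theorem~\ref{thm:cauty}); the results on G-spaces do not.
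\end{rmk}

\subsection{Acknowledgements}
Besides \cite{Harr}, this article borrows several ideas. Proposition~\ref{prop:thom} is a one-sided form of Scholze's criterion for cohomological smoothness \cite{Scholze}, and Definition~\ref{defn:translations} says that the tangent microbundle of $X$, in Milnor's sense, is locally trivial. Lemma~\ref{lem:loops} belongs to the extension theory developed by Dranishnikov \cite{DranishnikovSurvey}. Lemma~\ref{lem:mv} is the cohomological content of Knarr's double mapping cylinder \cite{Knarr}. The passage from there to the values $3,4,6$ goes back to M\"unzner \cite{Munzner} and Grove--Halperin \cite{GroveHalperin}. We give a direct argument, whose even-dimensional case imitates the classical action of a Weyl group on the cohomology of a flag manifold.

\section{Notation and terminology}
\begin{enumerate}[wide,labelindent=10pt,itemsep=6pt,label=\Roman*.]
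\item The letter $R$ denotes $\ZZ$ or a field. For a locally compact Hausdorff space $X$, we write $\Shv(X;\DD(R))$ for the $\infty$-category of sheaves on $X$ with values in the derived category of $R$. We do not hypercomplete. The six operations are available for all such spaces \cite{Volpe,Scholze}.
\item We write $\pi_X$ for the map from $X$ to a point, $R_X=\pi_X^*R$ for the constant sheaf, and $\omega_X=\pi_X^!R$ for the dualizing sheaf. The one-point compactification is $X^+=X\cup\{\infty\}$.
\item Cohomology means sheaf cohomology. The number $\dim_\ZZ X$ is the supremum of those $i$ for which $H^i_c(O;\ZZ)\neq0$ for some open $O\subseteq X$. It can be computed locally. For compact metrizable spaces of finite covering dimension, it equals the covering dimension by Alexandrov's theorem \cite{DranishnikovSurvey}.
\item A space is \emph{locally contractible} if each neighborhood of a point contains a smaller one whose inclusion is null-homotopic. For a metrizable space with this property, sheaf cohomology agrees with singular cohomology. If the space is also compact, each integral cohomology group is finitely generated \cite[\S\S\,II.17, III.1]{Bredon}.
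\item A locally compact, locally contractible space $X$ is a \emph{cohomology $d$-manifold} over $\ZZ$ if $\dim_\ZZ X$ is finite and $\omega_X$ is locally equivalent to $\ZZ_X[d]$. Products of such spaces are again such spaces, the compact ones satisfy Poincar\'e duality, and the metrizable ones with $d=1$ are topological manifolds \cite[\S\S\,V.9, V.16]{Bredon}.
\item ANR means absolute neighborhood retract for metrizable spaces. Iterated loop spaces of spheres are ANRs. We use Borsuk's homotopy extension theorem: if a map from a closed subset of a metrizable space to an ANR is homotopic to one that extends, then it extends too. See \cite{Hu} for this and the other standard facts about ANRs that we need.
\end{enumerate}

\section{The Gorenstein locus of a space with translations}\label{sec:gorenstein}
\subsection{Recollection on Serre functors}
Let $X$ be locally compact Hausdorff and let $k$ be a field. The category $\Shv(X;\DD(k))$ is dualizable. Its coevaluation object is $\Delta_*k_X$, where $\Delta$ is the diagonal, and its Serre functor is $S=\omega_X\otimes{-}$. Following \cite[\S\,4]{Harr}, a sheaf $F$ lies in the \emph{Gorenstein locus} if
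\[
\Hom(F,G)\longrightarrow\Hom(SF,SG)
\]
is an equivalence for every $G$. If $\omega_X$ is locally a shift of the constant sheaf, then $S$ is an equivalence and this holds for every $F$.

On a homology manifold, Harr computes $\Delta^!k_{X\times X}$ from $\omega_X$. We go in the other direction. Starting from one section of $\Delta^!R_{X\times X}[d]$, we trivialize $\omega_X$.

\subsection{Thom classes}
Let $B$ be a locally compact Hausdorff space and $j\colon U\hookrightarrow B$ an open subset. The graph $\gamma=(\id,j)\colon U\to U\times B$ is a closed embedding. Suppose that we are given maps
\[
\tau\colon\gamma_!R_U\longrightarrow R_{U\times B}[d]
\qquad\text{and}\qquad
\beta\colon\Gamma_c(B;R)[d]\longrightarrow R.
\]
Thus $\tau$ is a class in $H^d(U\times B;R)$ with support on the graph. For $y\in U$ it restricts to a class $\tau_y\in H^d_{\{y\}}(B;R)$. We write $\beta(\tau_y)$ for the value of $\beta$ on the image of $\tau_y$ in $H^d_c(B;R)$.

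\begin{prop}\label{prop:thom}
Suppose that $\beta(\tau_x)=1$ for some $x\in U$. Then $x$ has an open neighborhood $U_0$ such that $\omega_{U_0}\simeq R_{U_0}[d]$, and such that $H^i_c(O;R)=0$ for all $i>d$ and all open $O\subseteq U_0$.
\end{prop}
\begin{proof}
Let $\pr_U$ and $\pr_B$ be the projections of $U\times B$. The composite
\[
f\colon R_U\xrightarrow{\ \pr_{U!}\tau\ }\pi_U^*\Gamma_c(B;R)[d]\xrightarrow{\ \beta\ }R_U
\]
is a locally constant function on $U$. By base change, $f(y)=\beta(\tau_y)$. After shrinking $U$ we may assume that $f=1$.

For a sheaf $F$ on $U$, tensor $\tau$ with $\pr_U^*F$ and apply $\pr_{B!}$. By the projection formula and base change, this gives a natural map
\[
u_F\colon j_!F\longrightarrow\pi_B^*\pi_{U!}F[d].
\]
Fix $M\in\DD(R)$. On homotopy classes of maps we define
\[
\Hom(\pi_{U!}F,M)\xrightarrow{\ a\ }\Hom(j_!F,\pi_B^*M[d])\xrightarrow{\ b\ }\Hom(\pi_{U!}F,M)
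\]
by $a(\varphi)=\pi_B^*\varphi[d]\circ u_F$ and $b(\psi)=(\beta\otimes\id_M)\circ\pi_{B!}\psi$. Then
\[
ba(\varphi)=\varphi\circ(\beta\otimes\id)\circ\pi_{B!}u_F.
\]
The map $\pi_{B!}u_F$ is obtained by pushing $\tau\otimes\pr_U^*F$ forward to a point. Doing this along $\pr_U$ first identifies it with $\pi_{U!}(\pr_{U!}\tau\otimes F)$. Hence
\[
(\beta\otimes\id)\circ\pi_{B!}u_F=\pi_{U!}(f\cdot\id_F)=\id,
\]
and so $ba=\id$.

As functors of $F$, the source and target of $a$ are represented by $\pi_U^!M$ and $\pi_U^*M[d]$. By the Yoneda lemma,
\begin{equation}\label{eq:retract}
\pi_U^!M\text{ is a retract of }\pi_U^*M[d].
\end{equation}
Take $M=R$. The corresponding idempotent of $R_U[d]$ is a locally constant function with values in $\{0,1\}$. It cannot vanish near $x$, because the costalk $x^!\omega_U\simeq R$ is nonzero. Thus $\omega_U\simeq R_U[d]$ on a neighborhood $U_0$ of $x$.

Finally, let $M$ be an injective cogenerator of the category of $R$-modules. For $O\subseteq U_0$ open, \eqref{eq:retract} shows that
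\[
\Hom_R(H^i_c(O;R),M)=H^{-i}(O;\pi_U^!M)
\]
is a retract of $H^{d-i}(O;M)$. The latter vanishes for $i>d$.
\end{proof}

\subsection{Translations and balls}
For the rest of this section, $X$ is locally compact and second-countable Hausdorff.
\begin{defn}\label{defn:translations}
We say that $X$ has \emph{translations} at $x$ if there are open neighborhoods $U,V$ of $x$ and a continuous map $U\times V\to X$, $(y,v)\mapsto h_y(v)$, such that
\begin{enumerate}[label=(\roman*)]
\item $h_x(v)=v$ and $h_y(x)=y$ for all $v\in V$ and $y\in U$;
\item $\Theta(y,v)=(y,h_y(v))$ is an open embedding $U\times V\to U\times X$.
\end{enumerate}
A \emph{ball} about $x$ is an open neighborhood $B$ such that $B$ and $B^+\setminus\{x\}$ are contractible and $B^+$ is locally contractible.
\end{defn}
Given translations and a ball, we always shrink $U$ and $V$ so that $h_y(V)\subseteq B$ for all $y\in U$. Since $B^+\setminus\{x\}$ is contractible, the map
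\begin{equation}\label{eq:costalk}
H^*_{\{x\}}(X;R)\longrightarrow H^*_c(B;R)=\widetilde H^*(B^+;R)
\end{equation}
is an isomorphism. Since $B$ is contractible, these groups are, up to a shift, the reduced cohomology of $B$ at infinity.

\begin{thm}\label{thm:translations}
Suppose that $X$ has translations at $x$. Let $B$ be a ball about $x$ such that $H^*_c(B;k)\neq0$ for some field $k$. Then $B^+$ has the integral cohomology of a sphere $S^d$. Moreover, some neighborhood of $x$ has $\dim_\ZZ=d$ and has dualizing sheaf $R[d]$, for $R=\ZZ$ and for every field $R$.
\end{thm}
\begin{proof}
Let $t\in H^d_{\{x\}}(X;R)$, and let $\beta\colon\Gamma_c(B;R)[d]\to R$ take the value $1$ on $t$. Restrict $t$ to $V$ and pull it back to a class on $U\times V$ with support on $U\times\{x\}$. The open embedding $\Theta$ carries $U\times\{x\}$ onto the graph of $U\hookrightarrow B$. By excision we obtain a class $\tau$ on $U\times B$, supported on that graph, with $\tau_x=t$. Proposition~\ref{prop:thom} therefore applies. It gives $\omega_X\simeq R_X[d]$ near $x$, and hence
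\[
x^!R_X\simeq x^!\omega_X[-d]\simeq R[-d].
\]

If $R$ is a field and $H^*_c(B;R)\neq0$, then such $t$ and $\beta$ exist by \eqref{eq:costalk}. It follows that $H^*_c(B;R)$ has total dimension at most one, for every field $R$.

The groups $H^i_c(B;\ZZ)$ are finitely generated, since $B^+$ is compact and locally contractible. By the universal coefficient theorem, an element of prime order $\ell$ would contribute two dimensions to $H^*_c(B;\FF_\ell)$. So these groups are free, of total rank at most one, and by hypothesis they are not all zero. Thus $\Gamma_c(B;\ZZ)\simeq\ZZ[-d]$ for some $d$.

Now $t$ and $\beta$ exist in degree $d$ for every $R$, and Proposition~\ref{prop:thom} gives the remaining claims. The cohomological dimension is not smaller than $d$, because $t$ is nonzero in $H^d_c(O;\ZZ)$ for every open $O$ with $x\in O\subseteq B$.
\end{proof}

\subsection{Covering dimension}
The proof of Proposition~\ref{prop:thom} has an unstable version, provided that the class $t$ is spherical. Say that an ANR $Y$ is an \emph{extensor} for a compact metrizable space $D$ if every map from a closed subset of $D$ to $Y$ extends to $D$. The sphere $S^m$ is an extensor for $D$ if and only if $\dim D\leq m$.

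\begin{lem}\label{lem:loops}
Let $Y$ be a connected pointed ANR. If $\Omega Y$ is an extensor for $D$, then so is $Y$.
\end{lem}
\begin{proof}
It suffices to show that every map $f$ from a closed subset $A\subseteq D$ to $Y$ is null-homotopic. The set $A$ is a finite union of closed sets on which $f$ is null-homotopic. By induction we may assume that $A=A'\cup A''$, with $f$ null-homotopic on $A'$ and on $A''$.

Extend $f$ over the cone $CA'$. We must extend the resulting map on $A''\cup C(A'\cap A'')$ over $CA''$, and we are free to change it by a homotopy. After a homotopy it sends $A''$ and the cone point to the base point. It is then a map $A'\cap A''\to\Omega Y$. This extends over $A''$ by hypothesis, which gives the required extension over $CA''$.
\end{proof}

\begin{thm}\label{thm:covering}
In the situation of Theorem~\ref{thm:translations}, suppose that $d\geq1$. Then there is a pointed map $\sigma\colon S^d\to B^+$ inducing an isomorphism on singular homology, and it is a weak equivalence if $d\geq2$. If there is also a pointed map $S^j\wedge B^+\to S^{d+j}$ of degree one, then $x$ has a neighborhood of finite covering dimension.
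\end{thm}
\begin{proof}
The space $B^+$ is path-connected and has the singular homology of $S^d$. It is the union of the contractible open sets $B$ and $B^+\setminus\{x\}$. For $d\geq2$ their intersection is connected, since $H^1(B^+;\ZZ)=0$, and so $B^+$ is simply connected. The Hurewicz theorem now provides $\sigma$ for every $d\geq1$.

Put $m=d+j$, and let $g\colon B^+\to\Omega^jS^m$ be adjoint to the given map. Choose the orientation of $\sigma$ so that $g\sigma\in\Omega^mS^m$ has degree one. Let $D\subseteq U$ be a compact neighborhood of $x$ which contracts to $x$ inside $U$. We claim that
\[
Y=\Omega^mS^{m+d}
\]
is an extensor for $D$. Granting this, $m$ applications of Lemma~\ref{lem:loops} give $\dim D\leq m+d$.

Let $A\subseteq D$ be closed and let $f\colon A\to Y$ be a map. Extend $f$ to a compact neighborhood $O$ of $A$ in $B$. Choose a compact neighborhood $V_0\subseteq V$ of $x$ so small that $h_y(V_0)\subseteq O$ for $y\in A$, and that there is a homotopy
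\[
H_s\colon A\times V_0\longrightarrow Y,\qquad H_0(y,v)=f(h_yv),\qquad H_1(y,v)=f(y).
\]
This is possible because the two maps agree on $A\times\{x\}$ and $Y$ is an ANR.

The map $g$ is null-homotopic on $B^+\setminus\{x\}$. After a homotopy, it therefore sends the complement of the interior of $V_0$ to the base point. Define $G\colon U\times B^+\to\Omega^jS^m$ by
\[
G(y,z)=g(h_y^{-1}z)\quad\text{for }z\in h_y(V_0),
\]
and let $G(y,z)$ be the base point otherwise. This is continuous. The maps $\theta(y)=G(y,\sigma(-))\in\Omega^mS^m$ depend continuously on $y\in U$, and $\theta(x)$ has degree one. By the choice of $D$, the family $\theta|_D$ is homotopic to the constant family with value $\id_{S^m}$.

Since $Y$ is $(d-1)$-connected, $f\sigma$ extends from $\sigma^{-1}(O)$ to a map $\varphi\colon S^d\to Y$. Define $F\colon D\to Y$ by
\[
F(y)(w\wedge r)=\varphi(w)\bigl(G(y,\sigma w)(r)\bigr),\qquad w\in S^d,\ r\in S^j.
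\]
Let $y\in A$. Wherever $G(y,\sigma w)$ is not the base point, we have $\sigma w=h_yv$ for some $v\in V_0$, and then $\varphi(w)=H_0(y,v)$. Replacing $H_0$ by $H_s$ in the formula for $F$ gives a homotopy from $F|_A$ to the map $y\mapsto f(y)\circ\theta(y)$. This last map is homotopic to $f$. Hence $f$ extends to $D$, which proves the claim.
\end{proof}

\section{Ends of balls}\label{sec:ends}
To apply Theorem~\ref{thm:translations}, we need translations, and we need a ball whose end is not acyclic. In both of our geometries the translations are easy to find. The end is handled by a fixed point argument.

\subsection{Busemann spaces}
A \emph{G-space} is a metric space $(X,\rho)$ with more than one point that satisfies the following axioms \cite{Busemann}. Say that $y$ lies \emph{between} $x$ and $z$ if the three points are distinct and $\rho(x,y)+\rho(y,z)=\rho(x,z)$.
\begin{enumerate}[label=(\roman*)]
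\item Closed bounded sets are compact.
\item There is a point between any two distinct points.
\item Every point has a neighborhood such that, for distinct $x,y$ in it, $y$ lies between $x$ and some $z\in X$.
\item If $y$ lies between $x$ and $z_i$ for $i=1,2$, and $\rho(y,z_1)=\rho(y,z_2)$, then $z_1=z_2$.
\end{enumerate}
Such a space is geodesic, hence connected. Write $B(x,r)$ for an open metric ball.

\begin{prop}\label{prop:busemann}
A G-space has translations at every point $x$. For small $r$, the set $B=B(x,r)$ is a ball in the sense of Definition~\ref{defn:translations}, and $H^*_c(B;\FF_2)\neq0$.
\end{prop}
\begin{proof}
Choose $r$ so that axiom (iii) holds on $B(x,10r)$. Let $y\in B(x,r)$ and let $z\in B(y,5r)$ be different from $y$. By (i)--(iii), a segment from $y$ to $z$ can be prolonged to an isometric embedding $c\colon[-5r,5r]\to X$ with $c(0)=y$ and $c(\rho(y,z))=z$. By (iv) this embedding is unique, and so by the Arzel\`a--Ascoli theorem it depends continuously on $(y,z)$; see \cite[\S\S\,7--8]{Busemann}. Put
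\[
\delta_y^t(z)=c(t\rho(y,z))\quad\text{for }|t|\rho(y,z)\leq5r,\qquad\delta_y^t(y)=y.
\]
This is continuous in $(y,z,t)$. The reflection $s_y=\delta_y^{-1}$ is an involution of $B(y,5r)$ whose only fixed point is $y$.

For $y\in B$ let $m(y)=\delta_x^{1/2}(y)$ be the midpoint of $x$ and $y$, and put
\[
h_y=s_{m(y)}\circ s_x\colon B\longrightarrow X.
\]
Then $h_x=\id$ and $h_y(x)=y$. The map $(y,z)\mapsto(y,s_{m(y)}z)$ is an involution of the open set $\{(y,z)\in B\times X\mid\rho(z,m(y))<5r\}$. Hence $\Theta$ is an open embedding, and we have translations.

The maps $\delta^t_y$ contract small metric balls, so $X$ is locally contractible. They also identify the closure of $B$ with the cone on the sphere $S=\{z\mid\rho(x,z)=r\}$. Thus $B^+$ is the suspension of $S$, with $x$ as one of its poles. The space $S$ is a retract of $B(x,2r)\setminus\{x\}$, so it is locally contractible. It follows that $B$ is a ball.

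The reflection $s_x$ acts freely on $S$. Let $w\in H^1(S/s_x;\FF_2)$ be the class of the double cover. If $\widetilde H^*(S;\FF_2)$ vanished, the Gysin sequence would show that all powers of $w$ are nonzero. But $S/s_x$ is compact, so finitely many open sets trivialize the cover, and $w$ is nilpotent. Hence $H^*_c(B;\FF_2)=\widetilde H^{*-1}(S;\FF_2)\neq0$.
\end{proof}

\subsection{Recollection on compact polygons}\label{subsec:polygons}
Let $n\geq3$. A \emph{generalized $n$-gon} consists of a set $\cP$ of points, a set $\cL$ of lines and a set $\cF\subseteq\cP\times\cL$ of flags. The bipartite graph with edge set $\cF$ is required to have diameter $n$ and girth $2n$, and to have valence at least three at every vertex. The polygon is \emph{compact connected} if $\cP$ and $\cL$ are compact connected Hausdorff spaces and $\cF$ is closed. The fibers of
\[
\pi_1\colon\cF\to\cP\qquad\text{and}\qquad\pi_2\colon\cF\to\cL
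\]
are the \emph{line pencils} and the \emph{point rows}, respectively.

Let $W=\langle s_1,s_2\rangle$ be the dihedral group of order $2n$, with longest element $w_0$. Two flags have \emph{relative position} $s_i$ if they are distinct and lie in one fiber of $\pi_i$. They have relative position $w=s_{i_1}\cdots s_{i_\ell}$, for a reduced word, if they are joined by a sequence of flags with consecutive relative positions $s_{i_1},\dots,s_{i_\ell}$. Such a sequence is called a \emph{gallery}. It is determined by its end points and the word.

We use the following facts about a compact connected polygon. They are proved, with no assumption on dimension, in \cite{Kramer}; see also \cite[\S\,1]{GKK}.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The spaces $\cP,\cL,\cF$ are metrizable, and $\pi_1,\pi_2$ are locally trivial bundles. If $n$ is odd, then point rows and line pencils are homeomorphic.
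\item\label{P2} Each panel $\Lambda$ is connected and locally contractible. For every point $\infty\in\Lambda$, the \emph{punctured panel} $K=\Lambda\setminus\{\infty\}$ is contractible.
\item\label{P3} For each $0\in K$ there is a continuous addition on $K$ with neutral element $0$ and continuous right subtraction. Equivalently, $h_y(z)=z+y$ is a continuous family of homeomorphisms of $\Lambda$ fixing $\infty$, with $h_0=\id$ and $h_y(0)=y$.
\item\label{P4} Fix a flag $c$. The \emph{Schubert cell} $C_w$ of flags in relative position $w$ to $c$ is homeomorphic to a product of punctured panels, with one factor for each letter of a reduced word for $w$. Its union with the cells of smaller length is closed. If $w$ is shorter than $ws_i$, then $\pi_i$ maps $C_w$ homeomorphically onto its image. As $c$ varies, the top cells give open covers of $\cF$, $\cP$ and $\cL$.
\end{enumerate}

\subsection{Panels}
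A space $Z$ is \emph{locally equiconnected} if there are a neighborhood $N$ of the diagonal in $Z\times Z$ and a map $\lambda\colon N\times[0,1]\to Z$ with
\[
\lambda(y,z,0)=z,\qquad\lambda(y,z,1)=y,\qquad\lambda(y,y,t)=y.
\]
Such a space need not be an ANR, but the Lefschetz theorem still holds for it. The following is a special case of Cauty's results.
\begin{thm}[Cauty \cite{Cauty}]\label{thm:cauty}
Let $Z$ be a compact metrizable locally equiconnected space whose rational singular homology is finite-dimensional. Every continuous map $Z\to Z$ with nonzero Lefschetz number has a fixed point.
\end{thm}

\begin{lem}\label{lem:lec}
The panels and the flag space of a compact connected polygon are locally equiconnected.
\end{lem}
\begin{proof}
Let $c_t$ be a contraction of a punctured panel $K$, with $c_0=\id$. Then $c'_t=h_{c_t(0)}^{-1}\circ c_t$ is a contraction that fixes $0$. Hence $\lambda(y,z,t)=h_yc'_th_y^{-1}(z)$ is a map as above, defined for all $y,z\in K$. Products of punctured panels inherit such a map.

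By \ref{P4}, each of the spaces in question is covered by finitely many open sets $K_i$ carrying such maps $\lambda_i$. Choose continuous functions $\phi_i$ with values in $[0,1]$, with support in $K_i$ and with $\max_i\phi_i=1$. For $z$ close to $y$, run the homotopies $\lambda_i(y,-,t\phi_i(y))$ one after another. This moves $z$ to $y$, and it is stationary when $z=y$.
\end{proof}

We also need a theorem of Dold \cite{Dold}: a locally trivial bundle with contractible fiber over a metrizable space has a section, and its projection is a homotopy equivalence.

\begin{prop}\label{prop:panel}
A panel $\Lambda$ of a compact connected polygon has translations at every point $x$. For $\infty\neq x$, the set $K=\Lambda\setminus\{\infty\}$ is a ball about $x$, and $H^*_c(K;\QQ)\neq0$.
\end{prop}
\begin{proof}
The translations are given by \ref{P3}. The set $K$ is a ball by \ref{P2}, since $K^+=\Lambda$.

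By \ref{P3}, the first projection
\begin{equation}\label{eq:offdiagonal}
(\Lambda\times\Lambda)\setminus\Delta\longrightarrow\Lambda
\end{equation}
is a locally trivial bundle whose fiber is a punctured panel. It therefore has a section, which is a self-map of $\Lambda$ without fixed points. If $H^*_c(K;\QQ)=\widetilde H^*(\Lambda;\QQ)$ were zero, this map would have Lefschetz number one. That contradicts Theorem~\ref{thm:cauty} and Lemma~\ref{lem:lec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm:manifold}]
For a G-space or a panel, Propositions~\ref{prop:busemann} and~\ref{prop:panel} allow us to apply Theorem~\ref{thm:translations} at every point. The resulting integer $d$ is locally constant, hence constant. It is positive, because $X$ has no isolated points. So $X$ is a cohomology $d$-manifold. By \ref{P4}, the spaces $\cP$, $\cL$ and $\cF$ are locally products of panels, so they are cohomology manifolds as well. In each case the dualizing sheaf over a field is locally a shift of the constant sheaf. The Serre functor is therefore an equivalence.

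Consider a projective plane whose lines have $\dim_\ZZ=p$, and suppose that $p\geq2$. The Schubert cells show that $H^*(\cP;\FF_2)$ has one generator in each of the degrees $0$, $p$ and $2p$. By Poincar\'e duality, the generator of degree $p$ has nonzero square. This is also singular cohomology, so Adams' theorem \cite{Adams} gives $p\in\{2,4,8\}$. Since $\dim_\ZZ\cP=2p$, the last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm:covering}]
In both cases $\Sigma=B^+$ for a ball $B$, so $\Sigma$ is a cohomology $d$-sphere by Theorem~\ref{thm:translations}.

A locally contractible metrizable space of finite covering dimension is an ANR, so (i) implies (ii).

If $X$ is an ANR, then so is $\Sigma$. For a G-space this holds because $\Sigma$ is the suspension of a compact neighborhood retract of $X$. When $d\geq2$, the weak equivalence $\sigma$ of Theorem~\ref{thm:covering} is then a homotopy equivalence, and its inverse has degree one. When $d=1$, a generator of $H^1(\Sigma;\ZZ)$ is represented by a map to $S^1$. Thus (ii) implies (iii).

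Assume (iii). By Theorem~\ref{thm:covering}, some point has a neighborhood of finite covering dimension, and this dimension is $d$ by Alexandrov's theorem. Since $X$ is connected and has translations everywhere, any two points have homeomorphic neighborhoods. As $X$ is second-countable, $\dim X=d$.
\end{proof}

\section{The gonality of compact polygons}\label{sec:gonality}
Fix a compact connected generalized $n$-gon. By Theorem~\ref{thm:translations} and Proposition~\ref{prop:panel}, its point rows have the integral cohomology of $S^p$ and its line pencils have that of $S^q$, for some $p,q\geq1$. If $n$ is odd, then $p=q$ by \ref{P1}.

By the K\"unneth formula, the compactly supported cohomology of each Schubert cell is $\ZZ$ in a single degree, which we call its dimension. The dimensions of the cells increase strictly with their length. The cells of $\cP$ have dimensions $0,p,p+q,2p+q,\dots$, and those of $\cL$ have dimensions $0,q,p+q,p+2q,\dots$. The top cell of $\cF$ has dimension
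\[
N=\tfrac12\,n(p+q).
\]
Put
\[
A=H^*(\cF;\QQ),\qquad P=H^*(\cP;\QQ),\qquad L=H^*(\cL;\QQ).
\]
These are finite-dimensional graded-commutative algebras.

\begin{lem}\label{lem:mv}
The maps $\pi_1^*$ and $\pi_2^*$ are injective, and $A^i=P^i\oplus L^i$ for $0<i<N$.
\end{lem}
\begin{proof}
Let $\cF_\ell$ be the union of the cells of length at most $\ell$, and let $\cP_\ell$ and $\cL_\ell$ be its images. For $0<\ell<n$, the set $\cF_\ell\setminus\cF_{\ell-1}$ is the disjoint union of two open and closed cells. One of them maps homeomorphically onto $\cP_\ell\setminus\cP_{\ell-1}$ and maps into $\cL_{\ell-1}$. The other behaves in the same way with $\cP$ and $\cL$ exchanged.

Since $\cP_{n-1}=\cP$ and $\cL_{n-1}=\cL$, induction on $\ell$ shows that the composite
\[
\widetilde H^*(\cP;\QQ)\oplus\widetilde H^*(\cL;\QQ)\longrightarrow\widetilde H^*(\cF;\QQ)\longrightarrow\widetilde H^*(\cF_{n-1};\QQ)
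\]
is an isomorphism. The complement of $\cF_{n-1}$ is the top cell, so the second map is injective outside degree $N$.
\end{proof}

We regard $P$ and $L$ as subalgebras of $A$ from now on.

\begin{prop}\label{prop:even}
If $p$ and $q$ are even, then $n\in\{3,4,6\}$.
\end{prop}
\begin{proof}
All cells have even dimension. Hence $A$ is concentrated in even degrees, has total dimension $2n$, and has dimension at most two in each degree.

Let $E_w\subseteq\cF\times\cF$ be the space of pairs in relative position $w$. By \ref{P1} and \eqref{eq:offdiagonal}, the first projection $E_{s_i}\to\cF$ is a locally trivial bundle with contractible fiber. Choose a section $c\mapsto(c,f_i(c))$. The involution that exchanges the two factors of $E_{s_i}$ shows that the second projection is also a homotopy equivalence, and that $f_i\circ f_i\simeq\id$.

Take either of the two reduced words for $w_0$. The space of galleries of that type is an iterated pullback of the bundles $E_{s_i}$, so its projection to the initial flag is a homotopy equivalence. Taking end points maps it bijectively onto $E_{w_0}$. This bijection is a homeomorphism. Indeed, it is a base change of the end point map on the compact space of galleries in which repetitions are allowed, so it is proper.

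Thus $\pr_1\colon E_{w_0}\to\cF$ is a homotopy equivalence, and any two of its sections are homotopic. The graphs of the two alternating composites $f_1f_2f_1\cdots$ and $f_2f_1f_2\cdots$ of length $n$ are such sections. Consequently $f_1^*$ and $f_2^*$ define an action of $W$ on $A$.

An element $w\neq1$ acts through an alternating composite of length between $1$ and $n$. This composite sends each flag to a flag in a nontrivial relative position to it, so it has no fixed point. By Theorem~\ref{thm:cauty} and Lemma~\ref{lem:lec}, the trace of $w$ on $A$ is zero.

Hence $A$ is the regular representation of $W$. A primitive $n$-th root of unity is then an eigenvalue of $s_1s_2$ on some $A^i$, which is a rational vector space of dimension at most two. Such a root of unity has degree at most two over $\QQ$, and so $n\in\{3,4,6\}$.
\end{proof}

When a parameter is odd, the Euler characteristic of $\cF$ vanishes and the traces carry no information. We use derivations instead.

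\begin{lem}\label{lem:odd}
Suppose that $A=L\oplus aL=P\oplus bP$, where $a$ and $b$ are homogeneous of positive degrees $\alpha$ and $\beta$ and are not annihilated by any nonzero element of $L$ and $P$, respectively. Suppose that $\alpha$ is odd and $b^2=0$. Then $N\leq\alpha+\beta$ if $\beta$ is odd, and $N\leq2(\alpha+\beta)$ if $\beta$ is even.
\end{lem}
\begin{proof}
Define $\partial\colon A\to L$ and $\delta\colon A\to P$ by $\partial(l+al')=l'$ and $\delta(m+bm')=m'$. As $\alpha$ is odd, $A$ is an exterior algebra over $L$ on the generator $a$, and $\partial$ is a graded derivation of $A$. Since $b^2=0$, comparing the coefficients of $b$ in the Leibniz rule shows that
\[
\eta=\delta\partial|_P\colon P\longrightarrow P
\]
is a graded derivation of degree $-(\alpha+\beta)$.

We claim that $\eta\colon P^i\to P^{i-\alpha-\beta}$ is onto for $\alpha+\beta\leq i<N$. Let $m\in P^{i-\alpha-\beta}$. By Lemma~\ref{lem:mv} we can write $bm=m_1+l$ with $m_1\in P$ and $l\in L$, and then $\delta l=m$. In the same way $al=m_2+l_2$ with $m_2\in P^i$ and $l_2\in L$, and then $\partial m_2=l$. Hence $\eta(m_2)=m$, as claimed.

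If $\beta$ is odd, put $D=\eta$. If $\beta$ is even, put $D=\eta^2$. In both cases $D$ is a derivation of even negative degree. If the asserted inequality failed, the claim would give an element $u\in P$ of even positive degree with $Du=1$. Then $D(u^r)=ru^{r-1}$, so no power of $u$ would vanish. This is impossible in a finite-dimensional graded algebra.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm:gonality}]
If $p=q=1$, the panels are compact connected cohomology $1$-manifolds, hence circles, and Knarr's theorem \cite{Knarr} applies. If $p$ and $q$ are even, Proposition~\ref{prop:even} applies. In the remaining cases we may exchange points and lines so that $p$ is odd and $q\geq2$. We show that $n\leq4$.

The bundles $\pi_1$ and $\pi_2$ have cohomology spheres as fibers, so their Leray spectral sequences give Gysin sequences. Since $q\geq2$, the space $\cL$ has no cell of dimension one, and $H^1(\cL;\FF_2)=0$. Thus $\pi_2$ is orientable. As $\pi_2^*$ is injective, its Gysin sequence shows that $A$ is free over $L$ on $1$ and a class $a$ of degree $p$.

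Let $\mathfrak o=R^q\pi_{1*}\QQ$ be the orientation system of $\pi_1$. Its monodromy lies in $\{\pm1\}$.

\smallskip
\noindent\textit{Case 1.} $\mathfrak o$ is trivial.
\smallskip

In the same way, $A$ is free over $P$ on $1$ and a class $b$ of degree $q$. By Lemma~\ref{lem:mv} we may take $b\in L$. If $q$ is odd, then $b^2=0$. If $q$ is even, then $q\neq p$, so $\cL$ has no cell of dimension $2q$, and again $b^2=0$. Lemma~\ref{lem:odd} gives $N\leq2(p+q)$, that is, $n\leq4$.

\smallskip
\noindent\textit{Case 2.} $\mathfrak o$ is nontrivial.
\smallskip

Then $H^1(\cP;\FF_2)\neq0$, so $p=1$ and the point rows are circles. Regard a point row as a subspace of $\cP$. Its complement is a union of cells of dimension at least three, so $H^1(\cP;\FF_2)$ injects into the first cohomology of the row. Thus $\pi_1^*\mathfrak o$ has monodromy $-1$ around every fiber of $\pi_2$. It follows that $R\pi_{2*}\pi_1^*\mathfrak o=0$, and hence $H^*(\cF;\pi_1^*\mathfrak o)=0$.

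The Gysin sequence of $\pi_1$ with coefficients in $\mathfrak o$ now gives an isomorphism of $P$-modules
\[
P^{*-q-1}\xrightarrow{\ \sim\ }H^*(\cP;\mathfrak o).
\]
Since $\pi_1^*$ is injective, the Gysin sequence with constant coefficients is a short exact sequence of $P$-modules
\[
0\longrightarrow P\longrightarrow A\longrightarrow H^{*-q}(\cP;\mathfrak o)\longrightarrow0.
\]
So $A$ is free over $P$ on $1$ and a class $b$ of the odd degree $2q+1$. Lemma~\ref{lem:odd} gives $N\leq2q+2$. As $N=\frac12n(q+1)$, we again get $n\leq4$.
\end{proof}

We close with a space which shows why Section~\ref{sec:ends} is needed.
\begin{exam}
The Hilbert cube $Q$ is compact, homogeneous and locally contractible, and the complement of any point is contractible. It thus has all the properties listed for a panel in \ref{P2}, and the complement of one point is a ball about any other. But this ball has vanishing compactly supported cohomology, and $\dim_\ZZ Q$ is infinite. Homogeneity and local contractibility therefore do not suffice for Theorem~\ref{mainthm:manifold}. What prevents $Q$ from being a panel is the continuous family in \ref{P3}, which would give it a self-map without fixed points.
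\end{exam}

\end{document}
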